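\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\del}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{\bf KAM for the Vlasov--Poisson system:\\
pulsating galaxies and superposition of BGK waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
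We construct non-stationary time-periodic solutions of the three-dimensional
gravitational Vlasov--Poisson system which are Lipschitz continuous, compactly
supported and spherically symmetric. They accumulate at every Lipschitz,
compactly supported, spherical equilibrium. For the one-dimensional plasma
system we construct exact superpositions of two BGK waves, with prescribed phase
velocities, in every $W^{s,p}$ neighbourhood, $s<1+1/p$, of a homogeneous
equilibrium. Both results follow from one Nash--Moser bifurcation argument. The
linearized transport operator is reduced to constant coefficients by one
diffeomorphism of the torus for each level set of the distribution function.
After integration over the level sets, the coupling through the Poisson equation
is of lower order in spite of the small divisors.
\end{abstract}

\tableofcontents

\section{Introduction and Main results}

A basic question about collisionless matter is whether it can oscillate for all
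times without being damped. We study it for the gravitational Vlasov--Poisson
system
\begin{equation}\label{VPG}
\del_tf+v\cdot\nabla_xf-\nabla_xU\cdot\nabla_vf=0,\qquad
\Delta U=4\pi\int f\,dv,\qquad x,v\in\R^3,
\end{equation}
with $U\to0$ at infinity, which describes a galaxy. We also study it for the
system
\begin{equation}\label{VPP}
\del_tf+v\,\del_xf+E\,\del_vf=0,\qquad
\del_xE=\varkappa\Big(\int f\,dv-1\Big),\qquad \int_\T E\,dx=0,
\end{equation}
with $x\in\T:=\R/2\pi\Z$, $v\in\R$ and $\varkappa\neq0$, which for
$\varkappa>0$ describes a plasma.

The classical pulsating solutions of \eqref{VPG} are those of Kurth \cite{Ku}.
They are homogeneous balls, so that all the stars move in one harmonic potential,
and their distribution function is unbounded. In an inhomogeneous galaxy the
stars have different periods, and phase mixing works against any collective
oscillation. Pulsations have nevertheless been found numerically
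\cite{LG,RR}. For the \emph{linearized} equation, oscillating modes were studied
by Mathur \cite{Ma}, and rigorously by Had\v zi\'c, Rein and Straub \cite{HRS}
and by Kunze \cite{Kun}. For a family of light shells around a point mass, it is
proved in \cite{HRSS} that linear perturbations are damped when the equilibrium
is $C^1$, and are not damped when it is only Lipschitz or H\"older continuous.
These works leave open the existence of pulsating solutions of the
\emph{nonlinear} equation. As far as we know, no spherically symmetric example
with a bounded distribution function has been constructed.

The classical undamped solutions of \eqref{VPP} are the travelling waves of
Bernstein, Greene and Kruskal \cite{BGK}. Very regular perturbations of a stable
homogeneous equilibrium are Landau damped \cite{MV}. Lin and Zeng \cite{LZ}
proved that BGK waves exist in every $W^{s,p}$ neighbourhood of a homogeneous
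equilibrium if $s<1+1/p$. They also proved that for $s>3/2$ a solution which
stays for all times in a small $H^s$ neighbourhood of a Penrose stable
equilibrium has zero field. Simulations of nonlinear Landau damping, however,
typically end with \emph{two} waves moving in opposite directions \cite{Man}.
Buchanan and Dorning \cite{BD} constructed approximate superpositions of BGK
waves, while Isichenko \cite{Is} argued that the field must keep decaying. The
closest rigorous result that we know is due to Franzoi and Roulley \cite{FR}, who
construct quasi-periodic electron layers, that is, solutions of patch type. We
know of no exact superposition with continuous $f$, or close to a Maxwellian.

The two problems have the same difficulty. If the force is not stationary in
some frame, the motion of a particle is in general not integrable. Resonances
are dense, and $f$ must nevertheless be a first integral. We take $f$ to be
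constant across each resonant gap, a device proposed by Grad \cite{Gr} for the
pressure of a magnetic equilibrium. The gradient of $f$ is then carried by a
Cantor set of positive measure of KAM tori. These tori must be invariant for the
force which $f$ itself generates, and they are less regular than that force.

To close this loop we use the method by which Feola \cite{Fe}, following
\cite{IPT,BBM}, treats the quasi-linear NLS. There the perturbation of the
linearized operator has the same order as its main part. Before inverting the
operator, one conjugates it, starting with diffeomorphisms of the torus, to
constant coefficients plus a lower order remainder. The steps of our argument are
the following.

\smallskip
{\bf Reduction to constant coefficients.}
We label the level sets of $f$ by their rotation number $c$. On each of them a
diffeomorphism turns the transport operator into $\del_t+c\,\del_\theta$. This
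step is classical KAM theory. We use the frame of \cite{LGJV}, Whitney
dependence on $c$ as in \cite{Po}, and Hamilton's theorem in the manner of Herman
(see \cite{Bo}).

\smallskip
{\bf Inversion of the linearized operator.}
The level sets are coupled only through the field equation, which gains one
derivative. For each fixed $c$ the small divisors lose at least one derivative.
Our main observation is that after integration in $c$ they lose at most $3/4$ of
a derivative, whatever the Diophantine exponent. This is similar in spirit to
velocity averaging \cite{GLPS}. The linearized operator is therefore the identity
plus a compact operator, with tame bounds. No second Melnikov conditions are
needed, in contrast with \cite{Fe}.

\smallskip
{\bf Measure estimates.}
We remove resonant orbits from the support of $\nabla f$, and we do not remove
any value of the parameters. As a result the solutions form smooth curves rather
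than Cantor families. What remains is to find equilibria of this staircase type
which have the required linear modes.

\smallskip
All our solutions are nonnegative and constant along characteristics. The main
results are the following.

\begin{theorem}[Pulsating galaxies]\label{thmG}
Let $f_0\not\equiv0$ be a bounded, compactly supported, spherically symmetric
stationary solution of \eqref{VPG}, and let $\delta>0$. There exist
$T_0,\e_0>0$ and, for $|\e|<\e_0$, solutions $f_0+g_\e$ of \eqref{VPG} with the
following properties.
\begin{itemize}
\item[(i)] $g_\e\geq0$ is spherically symmetric, Lipschitz, $T_0$-periodic in
$t$, and supported in a fixed compact subset of $\R^6$. Moreover
$\|g_\e(t)\|_{L^1}+\|g_\e(t)\|_{W^{1,\infty}}<\delta$ for all $t$.
\item[(ii)] The mass $m_\e(t,r)$ of $g_\e(t)$ in the ball $|x|<r$ is a $C^\infty$
function of $(\e,t,r)$, and
\[
m_\e(t,r)=m^{(0)}(r)+\e\big(m^{(1)}(r)+m^{(2)}(r)\cos(2\pi t/T_0)\big)+O(\e^2),
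\qquad m^{(2)}\not\equiv0.
\]
\end{itemize}
In particular the minimal period is $T_0$ for small $\e\neq0$. The same holds
when $f_0$ is replaced by a point mass at the origin.
\end{theorem}

\begin{theorem}[Superposition of two BGK waves]\label{thmP}
Let $f_0(v)\geq0$ be a Schwartz function with $\int f_0=1$. Fix velocities
$v_1<v_2$, integers $k_1,k_2\geq1$ and real numbers $a_1,a_2\neq0$. Let
$1<p<\infty$, $0\le s<1+1/p$ and $\delta>0$. For all small $\e$ there is a
Lipschitz solution $f_\e\geq0$ of \eqref{VPP}, compactly supported in $v$, such
that
\[
\sup_{t\in\R}\Big(\|f_\e(t)-f_0\|_{W^{s,p}(\T\times\R)}
+\|(1+v^2)(f_\e(t)-f_0)\|_{L^1}\Big)<\delta .
\]
The field is $C^\infty$ in $(\e,t,x)$ and satisfies, uniformly on $\R\times\T$,
\[
E_\e(t,x)=\e\,a_1\sin k_1(x-v_1t)+\e\,a_2\sin k_2(x-v_2t)+O(\e^2).
\]
In the frame moving with velocity $v_1$ the solution is periodic in time, with
period $2\pi/(k_2(v_2-v_1))$.
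\end{theorem}

These solutions are not travelling waves. If $k_1=k_2$, $v_1=-v_2$ and $a_1=a_2$,
they are time-periodic, and standing waves to leading order. By \cite{LZ}, for
$p=2$ and stable $f_0$ the threshold $s=3/2$ cannot be exceeded.

The theorems have two limitations. In Theorem \ref{thmG} the part that pulsates
is a light shell surrounding $f_0$, and it bifurcates from a steady shell of
staircase type. We do not prove that the linear modes of smooth models continue
to nonlinear solutions. In Theorem \ref{thmP} we do not treat three or more
waves, for which small divisors also enter the field equation.

\section{Functional setting and scheme of the proof}

\subsection{Scale of Sobolev spaces}

We write $\|\cdot\|_s$ for the $H^s$ norm on a torus. Tame spaces and smooth tame
maps are understood as in \cite{Ha}. We use the following results from there
(Theorems III.3.3.1, II.3.1.1 and III.1.1.1).

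\begin{theorem}[Hamilton]\label{ham}
Let $\cA(p,z)$ be a smooth tame map between tame spaces, defined near
$(p_0,z_0)$, with $\cA(p_0,z_0)=0$.
\begin{itemize}
\item[(a)] Suppose that there are smooth tame maps $\cV(p,z)g$, linear in $g$,
and $\mathcal Q(p,z)\{g',g\}$, bilinear in $(g',g)$, such that
$d_z\cA\,\cV g=g+\mathcal Q\{\cA,g\}$. Then for $p$ near $p_0$ the equation
$\cA(p,z)=0$ has a solution $z(p)$ near $z_0$, and $p\mapsto z(p)$ is smooth
tame.
\item[(b)] The same conclusion holds, and the solution is locally unique, if
$d_z\cA$ is invertible near $(p_0,z_0)$ and the family of inverses is continuous
and tame.
\end{itemize}
\end{theorem}

Let $I$ be a compact interval and $\cD\subset I$ a compact set. Let $B$ be the
Banach algebra of Whitney $C^2$ jets on $\cD$. A \emph{family} is a function
$u(t,\theta,\psi;c)$ on $\T^3\times\cD$ whose Fourier coefficients $\hat u_n$
belong to $B$ and satisfy
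\[
|u|_s:=\sum_{n\in\Z^3}(1+|n|)^s\|\hat u_n\|_B<\infty\qquad\forall s\geq0 .
\]
Families form a tame space. Applying Whitney's linear extension operator to each
coefficient, we extend a family to all $c\in I$. The extension is $C^2$ in $c$
and smooth in the angles, with bounds given by the norms $|u|_s$. Products and
compositions with smooth functions are therefore smooth tame maps, by the usual
Moser estimates.

Set $D:=\del_t+c\,\del_\theta$, and denote by $\av{u}$ the average in
$(t,\theta)$. We work in one of two regimes.
\begin{itemize}
\item \emph{Periodic regime}: there are $\gamma,\tau>0$ such that
\begin{equation}\label{dio}
|\ell+ck|\geq\gamma\,(|\ell|+|k|)^{-\tau}\qquad
\forall c\in\cD,\ (\ell,k)\in\Z^2\setminus\{0\}.
\end{equation}
\item \emph{Steady regime}: $\cD=I$, $0\notin I$, and all functions are
independent of $t$.
\end{itemize}
Let $D^{-1}$ be the Fourier multiplier which inverts $D$ on functions with
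$\av u=0$ and vanishes on functions of $\psi$ alone. It is tame on families,
because the jet of $1/(\ell+ck)$ has norm at most $C(|\ell|+|k|)^{3\tau+2}$. In
the steady regime it is bounded on every $H^s$.

\subsection{Reversible structure}

We write the characteristic equations of both problems in the form
\begin{equation}\label{char}
\dot x=v,\qquad \dot v=E_0(x,\psi)+E(t,x),
\end{equation}
where $\psi$ is a parameter and $E$ is an unknown smooth function on $\T^2$.

\paragraph{Case (G).}
Consider a spherically symmetric shell around a unit point mass. Now $x$ is the
radius, $v$ is the radial velocity and $L$ is the squared angular momentum. The
phase volume is $4\pi^2dx\,dv\,dL$. Let $I:=[0.99,1.01]$ and $J:=[0.4,0.6]$. Fix
a smooth function $L:\T\to[1/3,2/3]$ with $L(\psi)=\psi$ on $J$. Fix
$\varphi\in C_c^\infty(\operatorname{int}J)$ with $\varphi\geq0$ and
$\int\varphi=1$, and $\chi\in C_c^\infty(0,2\pi)$ with $\chi=1$ on $[1/6,2]$. We
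regard $(0,2\pi)$ as a subset of $\T$ and set
\[
E_0:=\chi(x)\big(L(\psi)x^{-3}-x^{-2}\big),\qquad \varsigma:=1.
\]
Let $Z^0=(X^0,V^0)(\theta,\psi;c)$ be the radial Kepler motion of frequency
$c\in I$:
\[
X^0=c^{-2/3}(1-\mathsf e\cos u),\quad \theta=u-\mathsf e\sin u,\quad
\mathsf e^2=1-c^{2/3}L(\psi),\quad V^0=c\,\del_\theta X^0 .
\]
One has $1/6<X^0<2$. The curves $\theta\mapsto Z^0$ are oriented clockwise, and
they shrink as $c$ increases.

\paragraph{Case (P).}
Here the variable $\psi$ is absent, $\varphi:=1$, $E_0:=0$, $\varsigma:=-1$ and
$Z^0:=(\theta,c)$.

\medskip
Let $\cX$ be the tame space of smooth functions on $\T^2$ with
$E(-t,\varsigma x)=\varsigma E(t,x)$. In case (P) we also require zero average in
$x$. We look for $Z=(X,V)$ such that $Z-Z^0$ is a family,
\begin{equation}\label{par}
X(-t,-\theta)=\varsigma X(t,\theta),\qquad V(-t,-\theta)=-\varsigma V(t,\theta),
\end{equation}
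and
\begin{equation}\label{inv}
\cA(E,Z):=DZ-\big(V,\ E_0(X,\psi)+E(t,X)\big)=0 .
\end{equation}
Equation \eqref{inv} says that $t\mapsto Z(t,\theta+ct,\psi;c)$ solves
\eqref{char}. The words even and odd refer to the map
$(t,\theta)\mapsto(-t,-\theta)$.

\begin{defi}
A pair $(E^*,Z^*)$ is \emph{regular} if it is independent of $t$, it is $C^2$ in
$c$, it satisfies \eqref{par} and \eqref{inv} for all $c\in I$, and the following
conditions hold.
\begin{itemize}
\item[(R1)] For each $\psi$ the map $(\theta,c)\mapsto Z^*$ is an embedding of
$\T\times I$, whose curves are oriented and ordered like those of $Z^0$. In case
(G), $1/6<X^*<2$.
\item[(R2)] $(\del_\theta X^*,\del_\psi X^*)\neq0$ for $\psi\in J$. In case (P)
this means $\del_\theta X^*\neq0$.
\end{itemize}
\end{defi}

Conditions (R1) and (R2) are open in the $C^1$ topology. The pair $(0,Z^0)$ is
regular. Indeed, in case (G), $\del_\theta X^0$ vanishes only at $\theta=0,\pi$,
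and there $\del_\psi X^0=\mp c^{-2/3}\del_\psi\mathsf e\neq0$ for $\psi\in J$.

\subsection{Scheme of the proof}

\begin{proposition}[{\bf Reduction}]\label{red}
Let $(E^*,Z^*)$ be regular. In either regime there is a smooth tame map
$E\mapsto Z[E]$, defined near $E^*$ in $\cX$, which satisfies \eqref{par} and
\eqref{inv} on $\cD$. It gives the only solution near $Z^*$. In particular
$Z[E^*]=Z^*$.
\end{proposition}

We extend $Z[E]$ to $c\in I$ by extending $Z[E]-Z^*$. After shrinking the
neighbourhood of $E^*$, the extension satisfies (R1) and (R2) for every $t$.

Let $\nu(c)$ be an integrable weight supported in $\cD$. In case (P) we assume
$\int\nu=0$. Let $\Omega_c(t,\psi)$ be the region inside the curve
$\theta\mapsto Z[E]$ in case (G), and the region below it in case (P). Define
\begin{equation}\label{deff}
f(t,x,v,\psi):=\varphi(\psi)\int\nu(c)\,\one_{\Omega_c(t,\psi)}(x,v)\,dc .
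\end{equation}
For $c\in\cD$ the regions $\Omega_c$ are transported by the flow of \eqref{char}.
Hence $f$ is constant along characteristics. Let $\mathsf c(t,x,v,\psi)$ be the
$C^2$ function obtained by inverting the embedding in (R1). On the image of the
embedding,
\begin{equation}\label{stair}
f=\varphi(\psi)\int_{c<\mathsf c}\nu\quad\text{in case (G)},\qquad
f=\int_{c>\mathsf c}\nu\quad\text{in case (P)}.
\end{equation}
On each of the two complementary components, $f$ does not depend on $(t,x,v)$.
So \emph{$f$ is Lipschitz if $\nu$ is bounded}.

Define the push-forward $X_\sharp g$ by
\[
\int\phi(x)\,(X_\sharp g)(t,x)\,dx=\iint\phi(X)\,g\,d\theta\,d\psi
\qquad\forall\phi\in C^\infty(\T).
\]
By Green's formula the density $\varrho:=\iint f\,dv\,d\psi$ is
\begin{equation}\label{rho}
\varrho=\int\nu(c)\,X_\sharp(\varphi\,V\,\del_\theta X)\,dc .
\end{equation}
Denote by $\bar\varrho$ its average in $x$, which does not depend on $t$. The
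force generated by $f$ is
\begin{equation}\label{K}
\cK(\nu,E):=-\frac{\chi(x)}{x^2}\int_0^x\varrho\quad\text{in case (G)},\qquad
\cK(\nu,E):=\frac{\varkappa}{\bar\varrho}\,\del_x^{-1}(\varrho-\bar\varrho)
\quad\text{in case (P)}.
\end{equation}
Here $\del_x^{-1}$ is the primitive with zero average, and in case (P) we only
use weights for which $\bar\varrho$ is close to $1$. By \eqref{par},
$\cK(\nu,E)\in\cX$.

Suppose that $E=\cK(\nu,E)$. In case (G), $f/4\pi^2$ then solves \eqref{VPG} with
an additional unit mass at the origin, because $\chi=1$ and $L=\psi$ on the
support of $f$. In case (P), $f/\bar\varrho$ solves \eqref{VPP}.

\begin{proposition}[{\bf Regularization}]\label{reg}
The map $\cK$ is smooth tame. There is $\mu>0$ such that, for $E$ in a
neighbourhood of $E^*$, for every integer $s\geq2$ and every $\kappa>0$, the
operator $K:=d_E\cK(\nu,E)$ satisfies
\begin{equation}\label{gain}
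\|Kh\|_s\leq\kappa\|h\|_s+C_{s,\kappa}\big(1+\|E\|_{s+\mu}\big)\|h\|_1 .
\end{equation}
The constants are uniform for $\nu$ bounded in $L^\infty$ in the periodic regime,
and for $\nu$ bounded in $L^1$ in the steady regime.
\end{proposition}

\begin{proposition}[{\bf Nash--Moser}]\label{NM}
(i) Let $\cF(p,u)\in\cX$ be smooth tame near $(p_0,u_0)$, where $p$ belongs to a
Banach space and $u\in\cX$. Assume that $d_u\cF=1-K$, where $K$ satisfies
\eqref{gain} with $u$ in place of $E$. Assume that $\cF(p_0,u_0)=0$ and that
$d_u\cF(p_0,u_0)$ is injective on $\cX$. Then $d_u\cF$ is invertible near
$(p_0,u_0)$, and $\cF=0$ has a locally unique smooth solution $u(p)$ with
$u(p_0)=u_0$.

(ii) Let $\nu_\la$ be bounded weights, affine in $\la\in\R^m$. Let $E_\la$ be a
smooth family of fixed points of $\cK(\nu_\la,\cdot)$, with $E_{\la^*}=E^*$. Put
$K_\la:=d_E\cK(\nu_\la,E_\la)$. Assume that the kernel of $1-K_{\la^*}$ in $\cX$
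has dimension $m$, and that it contains $w_0$ such that
\begin{equation}\label{trans}
\big(\hat\la\cdot\del_\la K_\la\big)\big|_{\la=\la^*}\,w_0\notin(1-K_{\la^*})\cX
\qquad\forall\hat\la\in\R^m\setminus\{0\}.
\end{equation}
Then there is a smooth curve $(\la(\e),w(\e))$, with $\la(0)=\la^*$ and
$w(0)=w_0$, such that $E_{\la(\e)}+\e w(\e)$ is a fixed point of
$\cK(\nu_{\la(\e)},\cdot)$.
\end{proposition}

The last two propositions provide the bifurcation points.

\begin{proposition}[{\bf Steady shells}]\label{shell}
In case (G), for every small $\eta>0$, there are a set $\cD$ satisfying
\eqref{dio}, weights $\nu_\la\geq0$ and time-independent fixed points $E_\la$,
where $\la$ varies near some $\la^*>0$, such that $\|\nu_\la\|_{L^1}\leq C\eta$
and the hypotheses of Proposition \ref{NM}(ii) hold with $m=1$ and
$w_0=g^*(x)\cos t$. The constant $C$ does not depend on $\eta$.
\end{proposition}

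\begin{proposition}[{\bf Homogeneous states}]\label{hom}
In the setting of Theorem \ref{thmP}, assume $v_1=0$, $v_2=1/k_2$ and $s>1$.
There are a set $\cD$ satisfying \eqref{dio} and Lipschitz functions
$F_\la\in W^{s,p}(\R)$, affine in $\la\in\R^2$, with the following properties.
For small $\la$ they are nonnegative, have integral $1$ and a common compact
support, and $F'_\la$ is supported in $\cD$. The function $F:=F_\la|_{\la=0}$ can
be chosen as close to $f_0$ as we wish in $W^{s,p}$ and in $L^1((1+v^2)dv)$. The
hypotheses of Proposition \ref{NM}(ii) hold with $\nu_\la=-F_\la'$, $E_\la=0$,
$\la^*=0$ and $w_0=a_1\sin k_1x+a_2\sin(k_2x-t)$.
\end{proposition}

\subsection{Proof of Theorems \ref{thmG} and \ref{thmP}}

\begin{proof}[Proof of Theorem \ref{thmG}]
Propositions \ref{shell} and \ref{NM}(ii) give a curve of fixed points
$E_{\la(\e)}+\e g^*(x)\cos t+O(\e^2)$. Formula \eqref{deff} then gives
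nonnegative, uniformly Lipschitz, $2\pi$-periodic solutions $\tilde g_\e$ around
a unit point mass. They are supported in $1/6<|x|<2$, have bounded velocities,
and have mass at most $C\eta$. On $[1/6,2]$ the mass function is $-r^2E(t,r)$,
and outside this interval it is locally constant in $r$. This proves (ii) for
$\tilde g_\e$.

Let $M$ be the mass of $f_0$. For $R>0$ set
\[
g_\e(t,x,v):=M^{-1/2}R^{-3/2}\,
\tilde g_\e\big(M^{1/2}R^{-3/2}t,\ x/R,\ (R/M)^{1/2}v\big).
\]
This is a solution around the point mass $M$. Its mass is at most $CM\eta$, and
its $W^{1,\infty}$ norm is $O(1/R)$ as $R\to\infty$ with $\eta$ fixed. We choose
$\eta$ small, and then $R$ so large that (i) holds and $f_0$ is supported in
$|x|<R/6$. By Newton's theorem, $f_0$ acts on $g_\e$ as the point mass $M$, and
$g_\e$ exerts no force on $f_0$. Hence $f_0+g_\e$ solves \eqref{VPG}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmP}]
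We may assume $s>1$. A Galilean transformation gives $v_1=0$. The scaling
$f\mapsto\omega f(t/\omega,x,\omega v)$, $E\mapsto\omega^{-2}E(t/\omega,x)$ with
$\omega=k_2v_2$ replaces $\varkappa$ by $\omega^{-2}\varkappa$ and gives
$v_2=1/k_2$. Propositions \ref{hom} and \ref{NM}(ii) produce fields
$\e w_0+O(\e^2)$. By \eqref{stair} the corresponding solutions are
$f_\e=\bar\varrho^{-1}F_{\la(\e)}(\mathsf c)$.

As $\e\to0$ we have $\bar\varrho\to1$ and $\la(\e)\to0$. Moreover the maps
$(x,v)\mapsto(x,\mathsf c)$ tend to the identity in $C^2$ near the support,
uniformly in $t$. Since $s<2$, composition with these maps is uniformly bounded
on $W^{s,p}$, and it tends to the identity on smooth functions. Hence
$f_\e(t)\to F$ in $W^{s,p}$, uniformly in $t$. The supports are bounded, so the
convergence also holds in the weighted $L^1$ norm.
\end{proof}

\section{Reduction to constant coefficients}\label{secred}

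In this section we prove Proposition \ref{red}. We have $d_Z\cA=D-\mathsf M$,
where
\[
\mathsf M=\begin{pmatrix}0&1\\ \del_x(E_0+E)(t,X)&0\end{pmatrix}.
\]

\paragraph{Step 1. Change of frame.}
Let $P$ be the matrix with columns $Z_\theta=(X_\theta,V_\theta)$ and
$(-V_\theta,X_\theta)/|Z_\theta|^2$. It is well defined by (R1), and $\det P=1$.
The vector $P(\alpha,\beta)$ has the parity \eqref{par} if and only if $\alpha$
is odd and $\beta$ is even. The residual $\cA$ has the opposite parity, so it is
of the form $P(g_1,g_2)$ with $g_1$ even and $g_2$ odd.

Differentiating \eqref{inv} in $\theta$ gives
$(D-\mathsf M)Z_\theta=\del_\theta\cA$. The matrix $P^{-1}(DP-\mathsf MP)$ has
trace zero, because $\det P=1$ and $\operatorname{tr}\mathsf M=0$. Hence
\begin{equation}\label{frame}
P^{-1}(D-\mathsf M)P=D+\begin{pmatrix}0&-T\\0&0\end{pmatrix}
+\begin{pmatrix}e_1&0\\e_2&-e_1\end{pmatrix},\qquad
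\binom{e_1}{e_2}=P^{-1}\del_\theta\cA .
\end{equation}
This defines an even function $T$, which is smooth tame in $(E,Z)$.

\paragraph{Step 2. Non-degeneracy.}
At $(E^*,Z^*)$ the equation holds for all $c\in I$. Differentiating it in $c$
gives $(D-\mathsf M)\del_cZ^*=-Z^*_\theta$. Write $\del_cZ^*=P(\alpha,\beta)$.
Then \eqref{frame} gives
\[
c\,\alpha_\theta-T\beta=-1,\qquad c\,\beta_\theta=0 .
\]
So $\beta$ does not depend on $\theta$ (for $c=0$, by continuity), and
$\av T\beta=1$. Therefore $\av T$ stays away from zero for $(E,Z)$ near
$(E^*,Z^*)$.

\paragraph{Step 3. Approximate inverse.}
For $g_1$ even and $g_2$ odd, the system
\[
D\alpha-T\beta=g_1,\qquad D\beta=g_2
\]
has exactly one solution with $\alpha$ odd and $\beta$ even, namely
\begin{equation}\label{sol}
\beta=D^{-1}g_2-\frac{\av{g_1-g_2\,D^{-1}T}}{\av T},\qquad
\alpha=D^{-1}(g_1+T\beta).
\end{equation}
We used that $\av{g_2}=0$ and that $D^{-1}$ is skew-symmetric. For
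$g=P(g_1,g_2)$ define $\cV g:=P(\alpha,\beta)$. This map is smooth tame. By
\eqref{frame},
\[
d_Z\cA\,\cV g-g=P\,(e_1\alpha,\ e_2\alpha-e_1\beta).
\]
The right-hand side is a smooth tame bilinear expression in $(\cA,g)$, and it has
the parity of $g$. Theorem \ref{ham}(a) now gives the map $E\mapsto Z[E]$.

\paragraph{Step 4. Uniqueness.}
At a solution of \eqref{inv} we have $e_1=e_2=0$, so $\cV$ is a two-sided inverse
of $d_Z\cA$. Let $Z$ and $Z+w$ be two solutions near $Z^*$, for the same $E$. By
Taylor's formula $d_Z\cA\,w$ is quadratic in $w$. Applying $\cV$ we find, for a
fixed $\mu$,
\[
|w|_0\leq C|w|_\mu^2\leq C|w|_0\,|w|_{2\mu}.
\]
Hence $w=0$ if $|w|_{2\mu}$ is small. This proves Proposition \ref{red}. \qed

\medskip
We will need the derivative $\hat Z:=dZ[E]h$. It solves
$(D-\mathsf M)\hat Z=(0,h(t,X))$. Its normal component is
$\beta=X_\theta\hat V-V_\theta\hat X$, and by \eqref{sol}
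\begin{equation}\label{beta}
\beta=D^{-1}\big(X_\theta\,h(t,X)\big)+\av{b\,h(t,X)},\qquad
b:=\frac1{\av T}\Big(X_\theta\,D^{-1}T-\frac{V_\theta}{|Z_\theta|^2}\Big).
\end{equation}

\section{Regularization of the linearized operator}\label{secreg}

In this section we prove Proposition \ref{reg}. The map $\cK$ is smooth tame by
\eqref{rho}, Proposition \ref{red} and Lemma \ref{tech}. Put
$M_s:=1+\|E\|_{s+\mu}$. We take $\mu$ so large, and the neighbourhood of $E^*$ so
small, that $M_2$ is bounded and that the $C^s$ norms of $V$, $b$ and of the
first two derivatives of $X$ are at most $C_sM_s$, uniformly in $c$.

\paragraph{Step 1. The linearized density.}
For a test function $\phi$, an integration by parts shows that the variation of
$\int\phi(X)VX_\theta\,d\theta$ is $\int\phi(X)\beta\,d\theta$. Hence the
derivative of $\varrho$ in the direction $h$ is
\begin{equation}\label{drho}
\hat\varrho=\int\nu\,X_\sharp(\varphi\beta)\,dc .
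\end{equation}
Set $\hat\jmath:=\int\nu\,X_\sharp(\varphi V\beta)\,dc$. Since $DX=V$ and
$D\beta=X_\theta h(t,X)$,
\[
\frac{d}{dt}\int\phi(X)\beta\,d\theta
=\int\phi'(X)V\beta\,d\theta+\int\phi(X)h(t,X)X_\theta\,d\theta .
\]
The last integral vanishes in case (G). In case (P) it equals
$\int_\T\phi h\,dx$, which does not depend on $c$, and $\int\nu=0$. In both cases
$\del_t\hat\varrho+\del_x\hat\jmath=0$.

Thus the primitive of $\hat\varrho$ in $x$ has $x$-derivative $\hat\varrho$ and
$t$-derivative $-\hat\jmath$, up to averages in case (P). So the field equation
gains one derivative in both variables:
\begin{equation}\label{ell}
\|Kh\|_s\leq C_s\big(\|\hat\varrho\|_{s-1}+\|\hat\jmath\|_{s-1}
+M_s\|\hat\varrho\|_0\big).
\end{equation}
The last term accounts for the variation of $\bar\varrho$ in case (P). By Lemma
\ref{tech},
\begin{equation}\label{ell2}
\|Kh\|_s\leq C_s\int|\nu|\,
\big(\|\varphi\beta\|_{s-1}+M_s\|\varphi\beta\|_0\big)\,dc .
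\end{equation}

\paragraph{Step 2. Averaging of the small divisors.}
For a function $g(t,\theta,\psi;c)$ which is $C^1$ in $c\in I$, put
\[
[g]_s:=\sup_{c\in I}\big(\|g\|_s+\|\del_cg\|_{s-1}\big).
\]

\begin{lemma}\label{avg}
In the periodic regime,
$\displaystyle\int_\cD\|D^{-1}g\|_{s-3/4}\,dc\leq C\,[g]_s$ for every real $s$.
\end{lemma}

\begin{proof}
For $q=(\ell,k)\neq0$ write $|q|=|\ell|+|k|$ and $d_q(c)=|\ell+ck|$. We claim
that
\begin{equation}\label{log}
\int_\cD\frac{dc}{d_q(c)}\leq C\,\frac{\log(2|q|)}{|q|}.
\end{equation}
If $|\ell|\geq2(1+\max_I|c|)|k|$, then $d_q\geq|q|/C$ and the claim is clear.
Otherwise $|k|\geq|q|/C$. We then substitute $y=\ell+ck$, and note that
$\gamma|q|^{-\tau}\leq|y|\leq C|q|$ on $\cD$ by \eqref{dio}. This proves
\eqref{log}. It follows that
\[
W(c):=\sum_{q\in\Z^2\setminus\{0\}}\frac{1}{|q|^{5/4}d_q(c)}
\]
is integrable on $\cD$.

Write $n=(q,j)\in\Z^2\times\Z$ and $w_n=1+|n|$. Since
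$1/d_q\leq|q|^{5/4}W$, we have
\[
\|D^{-1}g\|_{s-3/4}^2\leq C\,W(c)\,S(c),\qquad
S(c):=\sum_{q\neq0,\ j}w_n^{2s-3/2}\,\frac{|q|^{5/4}}{d_q(c)}\,|\hat g_n(c)|^2 .
\]
We use \eqref{log}, the bound $|q|^{1/4}\log(2|q|)\leq Cw_n^{1/2}$, and
\[
\sup_I|\hat g_n|^2\leq
C\int_I\big(|\hat g_n|^2+|\hat g_n||\del_c\hat g_n|\big)\,dc .
\]
This gives
\[
\int_\cD S\,dc\leq C\sum_nw_n^{2s-1}\sup_I|\hat g_n|^2
\leq C\int_I\big(\|g\|_s^2+\|g\|_s\|\del_cg\|_{s-1}\big)\,dc\leq C[g]_s^2 .
\]
The lemma follows from $\int\sqrt{WS}\leq(\int W)^{1/2}(\int S)^{1/2}$.
\end{proof}

\paragraph{Step 3. Conclusion.}
Multiplication by $\varphi(\psi)$ commutes with $D^{-1}$ and with averaging. So
\eqref{beta} gives
\[
\varphi\beta=D^{-1}g+\av{\varphi\,b\,h(t,X)},\qquad
g:=\varphi\,X_\theta\,h(t,X).
\]
The function $g$ is defined for all $c\in I$ through the extension of $X$. A
derivative in $c$ produces at most one derivative of $h$. By Lemma \ref{tech},
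\[
[g]_s\leq C_s\big(\|h\|_s+M_s\|h\|_1\big),\qquad
\|\av{\varphi\,b\,h(t,X)}\|_{s-1}\leq C_s\big(\|h\|_{s-1}+M_s\|h\|_0\big).
\]
In particular $[g]_1\leq C\|h\|_1$. In the periodic regime, Lemma \ref{avg} and
interpolation give, for every $\kappa'>0$,
\[
\int_\cD\|D^{-1}g\|_{s-1}\,dc\leq C[g]_{s-1/4}
\leq\kappa'[g]_s+C_{s,\kappa'}[g]_1,\qquad
\int_\cD\|D^{-1}g\|_0\,dc\leq C\|h\|_1 .
\]
In the steady regime we have instead, for each $c$,
\[
\|D^{-1}g\|_{s-1}\leq C\|g\|_{s-1}\leq C_s(\|h\|_{s-1}+M_s\|h\|_0).
\]
We insert these bounds in \eqref{ell2}, use
$\|h\|_{s-1}\leq\kappa'\|h\|_s+C_{s,\kappa'}\|h\|_1$, and choose $\kappa'$ small
in terms of $s$ and $\kappa$. This proves \eqref{gain}. \qed

\section{Inversion of the linearized operator}\label{secinv}

In this section we prove Proposition \ref{NM}. Let $\cX^s$ be the closure of
$\cX$ in $H^s$, and let $\Pi_N$ be the projection onto the Fourier modes of order
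at most $N$.

\begin{proof}[Proof of (i)]
By \eqref{gain}, for $s\geq2$,
\begin{equation}\label{tail}
\|K(1-\Pi_N)\|_{\cX^s\to\cX^s}
\leq\kappa+C_{s,\kappa}(1+\|u\|_{s+\mu})N^{1-s}.
\end{equation}
Hence $K$ is compact on $\cX^s$, and $1-K$ has index zero. When we pass from
$\cX^2$ to its dense subspace $\cX^s$, the dimension of the kernel cannot
increase and that of the cokernel cannot decrease. So the kernel is the same for
all $s\geq2$, and it is contained in $\cX$. In particular $K_0:=K(p_0,u_0)$ is
such that $1-K_0$ is invertible on $\cX^2$.

Next, $K\to K_0$ in the operator norm of $\cX^2$ as $(p,u)\to(p_0,u_0)$. Indeed,
by \eqref{tail} the operator $(K-K_0)(1-\Pi_N)$ is uniformly small for large $N$.
For fixed $N$, $(K-K_0)\Pi_N\to0$ by continuity, since $\Pi_N$ has finite rank.

So in a neighbourhood of $(p_0,u_0)$ the operator $1-K$ is invertible on $\cX^2$,
with a uniform bound. It is then injective, and hence invertible, on every
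$\cX^s$. If $(1-K)h=g$, estimate \eqref{gain} with $\kappa=1/2$ gives
\[
\|h\|_s\leq2\|g\|_s+C_s(1+\|u\|_{s+\mu})\|g\|_2 .
\]
Thus the inverse is tame. It is continuous by the resolvent identity, and Theorem
\ref{ham}(b) applies.
\end{proof}

\begin{proof}[Proof of (ii)]
We divide the equation by the amplitude, as in \cite{CR}. Let
\[
\mathcal G(\e,\la,w):=w-\int_0^1d_E\cK(\nu_\la,E_\la+\sigma\e w)\,w\,d\sigma .
\]
This map is smooth tame. For $\e\neq0$ it vanishes if and only if $E_\la+\e w$ is
a fixed point of $\cK(\nu_\la,\cdot)$. Moreover
$d_w\mathcal G=1-d_E\cK(\nu_\la,E_\la+\e w)$.

Let $\Pi$ be the $L^2$ projection onto the kernel of $1-K_{\la^*}$, and identify
this kernel with $\R^m$. Set
\[
\cF(\e,u):=\mathcal G\big(\e,\ \la^*+\Pi u,\ w_0+(1-\Pi)u\big).
\]
Then $\cF(0,0)=0$. The operator $d_u\cF$ differs from $d_w\mathcal G$ by a tame
operator which factors through $\Pi$. It is therefore of the form $1-K$, with $K$
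satisfying \eqref{gain}. Finally
\[
d_u\cF(0,0)\hat u=(1-K_{\la^*})(1-\Pi)\hat u
-(\Pi\hat u\cdot\del_\la K_\la)|_{\la=\la^*}\,w_0 ,
\]
and this operator is injective by \eqref{trans}. We conclude by (i).
\end{proof}

\section{Measure estimates and choice of the equilibria}\label{secmeas}

\subsection{Proof of Proposition \ref{shell}}

The edge of the shell will consist of orbits whose frequency is slightly above
$1$. This near resonance compensates for the smallness of the mass. In this
subsection the constants do not depend on $\eta$.

\paragraph{Step 1. Steady shells.}
We work in the steady regime, at the regular pair $(0,Z^0)$. We apply Proposition
\ref{NM}(i) to $E-\cK(\nu,E)$ at $(\nu,E)=(0,0)$, with parameter
$\nu\in L^1(I)$. For small $\nu$ we obtain a fixed point $E(\nu)$, which depends
smoothly on $\nu$. The pair $(E(\nu),Z[E(\nu)])$ is regular, and $1-d_E\cK$ is
injective on functions independent of $t$.

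\paragraph{Step 2. The Cantor set.}
Put $\zeta=\zeta(c):=1-1/c$ and
\[
\cD:=\big\{c:\ \eta\leq\zeta\leq2\eta,\ \
\operatorname{dist}(\ell\zeta,\Z)\geq\eta^2\ell^{-2}\ \ \forall\ell\geq1\big\}.
\]
This set satisfies \eqref{dio}, with a constant $\gamma$ depending on $\eta$. For
each $\ell$ we remove from $[\eta,2\eta]$ at most $\ell\eta+2$ intervals of
length $2\eta^2\ell^{-3}$. The total is $O(\eta^2)$, so $|\cD|\geq\eta/2$ for
small $\eta$. For $\la$ in a compact subset of $(0,\infty)$ define
\[
\nu_\la:=\la\,\zeta\,\frac{\one_\cD}{|\cD|},\qquad E_\la:=E(\nu_\la).
\]
Then $\nu_\la$ is bounded and
$\|\nu_\la\|_{L^1}+\|\del_\la\nu_\la\|_{L^1}\leq C\eta$. So the corresponding
$X=X(\theta,\psi;c)$ satisfies
\begin{equation}\label{close}
\|X-X^0\|_{C^2}+\|\del_\la X\|_{C^0}\leq C\eta .
\end{equation}
We now pass to the periodic regime, at these regular pairs. By the uniqueness in
Proposition \ref{red}, the maps $\cK$ of the two regimes agree on nearby fields
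that are independent of $t$. So the $E_\la$ are still fixed points, and
$1-K_\la$ is injective on functions independent of $t$.

\paragraph{Step 3. The linearized operator.}
The function $X$ is even in $\theta$. By \eqref{close} it is strictly increasing
on $[0,\pi]$. Define $\theta_r\in[0,\pi]$ by $X(\theta_r)=r$, with $\theta_r=0$
if $r\leq\min X$ and $\theta_r=\pi$ if $r\geq\max X$.

Let $h=g(x)\cos\ell t$ with $\ell\geq1$. The average in \eqref{beta} vanishes,
and
\[
\beta=-\ell\,y\sin\ell t-c\,y_\theta\cos\ell t ,
\]
where $y$ is the odd periodic solution of
$-c^2y_{\theta\theta}-\ell^2y=X_\theta\,g(X)$. Hence
\[
\int_{\{X<r\}}\beta\,d\theta=-2c\,y(\theta_r)\cos\ell t .
\]
The Dirichlet Green function of this equation on $[0,\pi]$ is $c^{-1}\Gamma_\ell$,
where
\[
\Gamma_\ell(\theta,\theta'):=
\frac{\sin\big(\ell\min(\theta,\theta')/c\big)\,
\sin\big(\ell(\pi-\max(\theta,\theta'))/c\big)}{\ell\,\sin(\pi\ell/c)} .
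\]
From \eqref{K} and \eqref{drho} we obtain
\begin{equation}\label{kernel}
\begin{aligned}
(K_\la h)(t,r)&=\frac{\cos\ell t}{r^2}\int G_\ell(r,r')\,g(r')\,dr',\\
G_\ell(r,r')&:=\frac{2\la}{|\cD|}\int_\cD\!\int\varphi(\psi)\,\zeta\,
\Gamma_\ell(\theta_r,\theta_{r'})\,d\psi\,dc .
\end{aligned}
\end{equation}
This is a kernel of the type introduced by Mathur \cite{Ma}; see also
\cite{HRS,Kun}. It is symmetric, and it is supported in $[1/6,2]^2$, where
$\chi=1$.

Let $\mathsf K_\ell$ be the compact self-adjoint operator on $L^2(1/6,2)$ with
kernel $G_\ell(r,r')/(rr')$. If $h$ is in the kernel of $1-K_\la$, then $rg$ is a
fixed vector of $\mathsf K_\ell$. Conversely, every fixed vector of $\mathsf K_1$
is smooth and gives an element of the kernel. Indeed, for $\ell=1$ the map
$X_\theta g(X)\mapsto y_\theta$ loses no derivatives, so by \eqref{drho} and
Lemma \ref{tech} the integral operator in \eqref{kernel} maps $H^s$ to $H^{s+1}$
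for every integer $s\geq0$.

\paragraph{Step 4. The limit $\eta\to0$.}
We first bound the high harmonics. We have
\[
|G_\ell|\leq\frac{C\eta}{\ell\,|\cD|}
\int_\cD\frac{dc}{\operatorname{dist}(\ell\zeta,\Z)} .
\]
If $\ell\leq1/(4\eta)$, the distance is at least $\ell\eta$, so
$|G_\ell|\leq C\ell^{-2}$. If $\ell>1/(4\eta)$, the integral is at most
\[
C\,\frac{\ell\eta+2}{\ell}\,\log\frac{\ell}{\eta}\leq C\eta\log\ell .
\]
In both cases
\begin{equation}\label{high}
\|\mathsf K_\ell\|\leq C\,\ell^{-1}\log\ell\qquad\forall\ell\geq2 .
\end{equation}

For fixed $\ell$ we have $\zeta/\sin(\pi\ell/c)\to(-1)^{\ell+1}/(\pi\ell)$ as
$\eta\to0$. Let $\theta_r^0$ be the function $\theta_r$ of the Kepler orbit with
$c=1$. By \eqref{close}, $G_\ell\to\la G_\ell^0$ uniformly, where
\[
G_\ell^0(r,r')=\frac{2}{\pi\ell^2}\int\varphi(\psi)\,
\sin(\ell\theta^0_r)\,\sin(\ell\theta^0_{r'})\,d\psi .
\]
Let $\mathsf K_\ell^0$ be the corresponding operators. The intervals
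$(1-\mathsf e,1+\mathsf e)$ swept by the Kepler orbits are nested. Let
$\mathcal I$ be their union over the set $\{\varphi>0\}$. All the kernels
$G_\ell^0$ vanish outside $\mathcal I\times\mathcal I$, and $G_1^0>0$ on
$\mathcal I\times\mathcal I$. By Jentzsch's theorem on positive kernels,
$\|\mathsf K_1^0\|$ is a simple eigenvalue of $\mathsf K_1^0$.

For $\ell\geq2$ and $0<\theta<\pi$ one has $|\sin\ell\theta|<\ell\sin\theta$.
Hence $|G_\ell^0|<G_1^0$ on $\mathcal I\times\mathcal I$. Testing on a top
eigenfunction of $\mathsf K_\ell^0$ and on its modulus gives
$\|\mathsf K_\ell^0\|<\|\mathsf K_1^0\|$.

Fix a short compact interval $\Lambda$ centred at $1/\|\mathsf K_1^0\|$. By these
facts and \eqref{high}, the following holds for small $\eta$.
\begin{itemize}
\item For all $\la\in\Lambda$, $\|\mathsf K_\ell\|<1$ for $\ell\geq2$, and the
second eigenvalue of $\mathsf K_1$ is smaller than $1$.
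\item The first eigenvalue of $\mathsf K_1$ is smaller than $1$ at the left end
of $\Lambda$, and larger than $1$ at the right end.
\end{itemize}
By continuity the first eigenvalue equals $1$ at some $\la^*\in\Lambda$. Let
$rg^*$ be a corresponding eigenfunction. Expanding in the functions
$\cos\ell t$, we see that the kernel of $1-K_{\la^*}$ in $\cX$ is spanned by
$w_0=g^*(x)\cos t$.

\paragraph{Step 5. Transversality.}
Since $G_1$ is symmetric, the functional
$h\mapsto\iint h\,r^2g^*(r)\cos t\,dr\,dt$ vanishes on the range of
$1-K_{\la^*}$. So \eqref{trans} holds if $\Phi'(\la^*)\neq0$, where
\[
\Phi(\la):=\iint G_1\,g^*g^*\,dr\,dr'
=\frac{2\la}{|\cD|}\int_\cD\!\int\varphi\int_0^\pi\!\!\int_0^\pi
\zeta\,\Gamma_1(\theta,\theta')\,z(\theta)z(\theta')\,
d\theta\,d\theta'\,d\psi\,dc
\]
and $z:=X_\theta\,g^*(X)$. The function $\zeta\Gamma_1$ does not depend on $\la$.
It vanishes on the boundary of $[0,\pi]^2$, and it is Lipschitz uniformly in
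$\eta$. Moreover
\[
\del_\la z=\del_\theta\big(g^*(X)\,\del_\la X\big),\qquad
\int_0^\pi|z|\,d\theta\leq\|g^*\|_{L^1}.
\]
We integrate by parts in $\theta$, and use \eqref{close} and \eqref{L1}. Since
$\Phi(\la^*)=\|rg^*\|_{L^2}^2$, we obtain
\[
\Phi'(\la^*)=\frac1{\la^*}\|rg^*\|_{L^2}^2+O(\eta)\,\|g^*\|_{L^2}^2 .
\]
This is positive for small $\eta$, which proves Proposition \ref{shell}. \qed

\subsection{Proof of Proposition \ref{hom}}

At $E=0$ we have $X=\theta$, $T=1$ and $\beta=D^{-1}h$. For a profile $F$ with
$\int F=1$, and for $k\geq1$, formulas \eqref{K} and \eqref{drho} with
$\nu=-F'$ give
\begin{equation}\label{disp}
\begin{aligned}
(1-K)\sin(\ell t+kx)&=\Big(1-\frac{\varkappa}{k^2}\,H_F(-\ell/k)\Big)
\sin(\ell t+kx),\\
H_F(u)&:=\int\frac{F'(v)}{v-u}\,dv .
\end{aligned}
\end{equation}
These sines span a dense subspace of $\cX$. So we need
\begin{equation}\label{need}
\varkappa H_F(v_i)=k_i^2\quad(i=1,2),\qquad
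\varkappa H_F(u)\neq k^2\quad\forall u\in\mathbb Q\setminus\{v_1,v_2\},\ k\geq1 .
\end{equation}
Under \eqref{need}, the kernel of $1-K$ is spanned by $\sin k_1x$ and
$\sin(k_2x-t)$. Write $s=1+\sigma$, with $0<\sigma<1/p$.

\paragraph{Step 1. Creation of the two modes.}
This step follows \cite{LZ}. We first approximate $f_0$ by a smooth function
$F^{(1)}$ with integral $1$, whose support is an interval $[v_-,v_+]$. We require
that $F^{(1)}$ is positive in the interior, that the interior contains $v_1$ and
$v_2$, and that $F^{(1)}$ is monotone near the two ends.

If $\Theta$ is compactly supported, the function $\rho\,\Theta((v-v_i)/\rho)$ has
$W^{s,p}$ norm $O(\rho^{1+1/p-s})$, which tends to zero with $\rho$. This bound
is uniform for $\Theta$ bounded in $C^2$ with a fixed support. So we may cut off
$F^{(1)}-F^{(1)}(v_i)$ near $v_i$, renormalize, and assume that $F^{(1)}$ is
constant near $v_1$ and near $v_2$.

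Now fix $\Theta\in C_c^\infty(\R)$, constant near $0$, with $\int\Theta=0$ and
$\int\Theta'(y)/y\,dy=1$. Put
\[
F^{(2)}:=F^{(1)}+\sum_{i=1,2}b_i\,\rho\,\Theta\big((v-v_i)/\rho\big).
\]
Then $H_{F^{(2)}}(v_i)=H_{F^{(1)}}(v_i)+b_i+O(\rho)(|b_1|+|b_2|)$. For small
$\rho$ we can choose bounded $b_1,b_2$ such that $F^{(2)}$ satisfies the
equalities in \eqref{need}. The function $F^{(2)}$ is close to $F^{(1)}$ and has
all the properties listed above.

\paragraph{Step 2. Removal of the resonances.}
Fix $\tau$ with $(\tau+1)(1-\sigma p)>2$. Let $I:=[v_--1,v_++1]$ and
\[
\cD:=\big\{c\in[v_-,v_+]:\ |\ell+ck|\geq\gamma k^{-\tau}\ \
\forall k\geq1,\ \ell\in\Z\big\}.
\]
The set $N:=[v_-,v_+]\setminus\cD$ is a union of intervals $N_j$. For each $k$
there are $O(k)$ of them, of length at most $2\gamma k^{-\tau-1}$. Since
indicator functions take only the values $0$ and $1$,
\[
|\one_N(v)-\one_N(v')|^p\leq\sum_j|\one_{N_j}(v)-\one_{N_j}(v')|^p .
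\]
Using the Gagliardo norm we find
\begin{equation}\label{gaps}
\|\one_N\|^p_{W^{\sigma,p}}\leq C\sum_j|N_j|^{1-\sigma p}
\leq C\gamma^{1-\sigma p}\sum_{k\geq1}k^{1-(\tau+1)(1-\sigma p)}
\longrightarrow0\qquad(\gamma\to0).
\end{equation}

Fix a compact interval $I_0\subset(v_-,v_+)\setminus\{v_1,v_2\}$. Let $Y$ be the
Banach space of $C^1$ functions on $\R$ supported in $I_0$. Consider the four
functionals
\[
\mathsf L(g):=\Big(\int g,\ \int vg,\ \int\frac{g}{v-v_1},\
\int\frac{g}{v-v_2}\Big).
\]
They are independent on $Y$. Let $g^{(2)}$ be the derivative of $F^{(2)}$, which
vanishes near $v_1$ and $v_2$. Since $|N|\to0$, for small $\gamma$ there is
$g\in Y$ with
\begin{equation}\label{aff}
\mathsf L\big((g^{(2)}+g)\one_\cD\big)=\mathsf L(g^{(2)}),
\end{equation}
and $g$ can be chosen so that it tends to zero in $Y$ as $\gamma\to0$. Define
\[
F(v):=\int_{-\infty}^v(g^{(2)}+g)\one_\cD .
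\]
This function is Lipschitz and supported in $[v_-,v_+]$. It has integral $1$, and
it satisfies the equalities in \eqref{need}. By \eqref{gaps}, $F\to F^{(2)}$ in
$W^{s,p}$ and uniformly. Near the two ends of $[v_-,v_+]$ the function $F$ is
monotone. On the remaining compact part, which we take to contain $I_0$, it is
strictly positive for small $\gamma$. So $F\geq0$.

\paragraph{Step 3. The other modes.}
Fix a small $\gamma$. A rational number $u$ is at positive distance from $\cD$.
If $u\neq v_1,v_2$, the five functions
\[
1,\quad v,\quad\frac1{v-v_1},\quad\frac1{v-v_2},\quad\frac1{v-u}
\]
are linearly independent on $\cD\cap I_0$, because this set has positive measure.
Hence each condition $\varkappa H_F(u)=k^2$ defines a proper closed affine
subspace of the space of solutions $g\in Y$ of \eqref{aff}. There are countably
many such conditions. By Baire's theorem, an arbitrarily small change of $g$
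gives all of \eqref{need}.

Finally choose $g_1,g_2\in Y$ with $\mathsf L(g_1\one_\cD)=(0,0,1,0)$ and
$\mathsf L(g_2\one_\cD)=(0,0,0,1)$. Set
\[
F_\la:=F+\int_{-\infty}^v(\la_1g_1+\la_2g_2)\one_\cD .
\]
The difference $F_\la-F$ is supported in $I_0$ and has integral zero. So
$F_\la\geq0$ for small $\la$. By \eqref{disp},
\[
(\hat\la\cdot\del_\la K_\la)\,w_0=\varkappa\Big(
\frac{\hat\la_1a_1}{k_1^2}\sin k_1x+\frac{\hat\la_2a_2}{k_2^2}\sin(k_2x-t)\Big).
\]
For $\hat\la\neq0$ this is a nonzero element of the kernel of $1-K$ at $\la=0$.
That kernel is orthogonal to the range, so \eqref{trans} holds. This proves
Proposition \ref{hom}. \qed

\appendix
\section{Technical Lemmata}

\begin{lemma}\label{tech}
Let $X(t,\theta,\psi)$ be smooth and close in $C^1$ to $X^*(\cdot\,;c)$, for some
$c\in I$. Let $b$ be smooth and belong to a bounded subset of $C^0$. Put
$N_s:=1+\|b\|_{C^s}+\|dX\|_{C^s}$. For every integer $s\geq0$ and all smooth
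functions $h(t,x)$ and $g(t,\theta,\psi)$, with $g$ supported in
$\{\psi\in\operatorname{supp}\varphi\}$,
\[
\|\varphi\,b\,h(t,X)\|_s\leq C_s\big(\|h\|_s+N_s\|h\|_0\big),\qquad
\|X_\sharp(bg)\|_s\leq C_s\big(\|g\|_s+N_s\|g\|_0\big).
\]
Moreover the map $(X,g)\mapsto X_\sharp(\varphi g)$ is smooth tame.
\end{lemma}

\begin{proof}
By (R2), $\T\times J$ is covered by finitely many rectangles, on each of which
either $|X_\theta|$ or $|X_\psi|$ is bounded below. Changing variable in that
direction we get, for each $t$,
\begin{equation}\label{L1}
\iint_{\T\times J}|\phi(X)|\,d\theta\,d\psi\leq C\|\phi\|_{L^1}.
\end{equation}
This gives the first estimate for $s=0$, and the second one by duality.

Let $\nabla$ and $\operatorname{div}$ act in the variables $(\theta,\psi)$, and
put $\mathbf Y:=\nabla X/|\nabla X|^2$. Integration by parts gives
\[
\del_xX_\sharp g=X_\sharp\operatorname{div}(g\mathbf Y),\qquad
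\del_tX_\sharp g=X_\sharp\big(\del_tg-\operatorname{div}(gX_t\mathbf Y)\big).
\]
We differentiate $s$ times, using these formulas for $X_\sharp(bg)$ and the chain
rule for $\varphi\,b\,h(t,X)$. Each resulting term contains a derivative of order
$j\leq s$ of $g$ or of $h$. Its coefficient is a product of derivatives of $b$
and of smooth functions of $dX$, of total order at most $s-j$. By interpolation
this coefficient is bounded by $C_sN_{s-j}$. The estimates now follow from the
case $s=0$ and from
\[
N_{s-j}\|h\|_j\leq C_s\big(N_0\|h\|_s+N_s\|h\|_0\big).
\]

Finally, testing against a function $\phi$ shows that
\[
(X+\hat X)_\sharp(\varphi g)-X_\sharp(\varphi g)
=-\int_0^1\del_x\,(X+\sigma\hat X)_\sharp(\varphi g\hat X)\,d\sigma .
\]
Together with the estimates, this shows that the map is continuous and
differentiable, and that its derivative in $X$ is
$-\del_xX_\sharp(\varphi g\hat X)$. This is an expression of the same type, so by
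induction all the derivatives exist and are tame.
\end{proof}

\end{document}
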